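\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\Om}{\Omega}
\newcommand{\De}{\Delta}
\newcommand{\Si}{\Sigma}
\newcommand{\er}{\Diamond}
\newcommand{\se}{\stackrel{s}{\hookrightarrow}}
\newcommand{\intt}{\operatorname{int}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ham}{\operatorname{Ham}_c}

\title[Ellipsoid embeddings in higher dimensions]{Ellipsoid embeddings in Hirzebruch manifolds and balls of dimension at least six}
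\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{symplectic embeddings in higher dimensions, symplectic capacity function, Ekeland--Hofer capacities}
\subjclass{53D05, 53D35}

\begin{document}

\begin{abstract}
Uncountably many Hirzebruch surfaces have an infinite staircase in their ellipsoid embedding function. We solve the corresponding problem in every dimension $2n\ge 6$. For the one-point blowups of $\C P^n$, for the ball and for all polydiscs, the capacity function of $E(1,\dots,1,z)$ is the maximum of the volume bound and at most two elementary obstructions. For arbitrary ellipsoids in the six-dimensional ball, we show that volume and the Ekeland--Hofer capacities decide the embedding problem up to a shift of one in the index. The same holds in all dimensions when at most one axis of the ellipsoid is longer than the ball. The embeddings come from a single criterion: volume is the only obstruction once polynomials of suitable degrees cut out a curve of positive genus in the target.
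\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}\label{ss:over}

For $a=(a_1,\dots,a_n)$ with positive entries, let
$$
E(a)=\Bigl\{\zeta\in\C^n\ \Big|\ \sum_i \frac{\pi|\zeta_i|^2}{a_i}\le 1\Bigr\}
$$
be the closed ellipsoid, and let $B$ be the interior of $E(1,\dots,1)$. The {\bf capacity function} of a $2n$-dimensional symplectic manifold $(X,\om)$ is
$$
c_X(a):=\inf\{\la\ |\ E(a)\se \la X\},\qquad \la X:=(X,\la\om).
$$
It is bounded below by the {\bf volume constraint} $V_X(a)$, the value of $\la$ at which the two volumes agree. For $z\ge1$ we abbreviate $c_X(1,\dots,1,z)$ to $c_X(z)$.

In dimension four this function is remarkably intricate. McDuff and Schlenk~\cite{ball} found that $c_B$ contains an infinite staircase. For the Hirzebruch surfaces $H_b$, new staircases were found in \cite{ICERM}, and Magill and McDuff~\cite{MM} showed that arithmetic symmetries propagate them to infinitely many families. The papers \cite{MMW,MPW} then proved that, apart from countably many points, the parameters $b$ with a staircase form a Cantor set. Usher~\cite{usher} found similar families for polydiscs.

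All of this rests on the theory of exceptional spheres in four-manifolds, and much less is known in higher dimensions. Guth~\cite{Guth} showed that there are unexpected embeddings. Buse and Hind~\cite{BH1,BH2} computed parts of $c_B$ in dimension six, and proved that volume is the only obstruction beyond a large threshold. Most later work, such as \cite{HK,MSi}, concerns stabilized problems, in which volume plays no role.

Our first result computes the function completely for the higher-dimensional versions of both four-dimensional families. For $0\le b<1$, the {\bf Hirzebruch manifold} $H_b$ is the toric blowup of $\C P^n$ at one point, in which a general line has area $1$ and a line in the exceptional divisor has area $b$. The polydisc $P(b_1,\dots,b_n)$ is the product of open discs of areas $b_1\le\dots\le b_n$.

\begin{thm}\label{thm:Hb}
Let $n\ge3$. For all $b\in[0,1)$ and $z\ge1$,
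$$
c_{H_b}(z)=\max\Bigl\{\ \frac1{1-b},\ \ \min(z,2),\ \ \Bigl(\frac z{1-b^n}\Bigr)^{1/n}\Bigr\}.
$$
The formula with $b=0$ also gives $c_B(z)$. Further,
$$
c_{P(b_1,\dots,b_n)}(z)=\max\Bigl\{\ \frac1{b_1},\ \ \Bigl(\frac z{n!\,b_1\cdots b_n}\Bigr)^{1/n}\Bigr\}.
$$
\end{thm}

Thus in these families the staircases are confined to dimension four.

Our second result concerns ellipsoids of arbitrary shape. Let $e_k(a)$ be the $k$th smallest of the positive multiples of $a_1,\dots,a_n$, counted with repetition. This is the $k$th Ekeland--Hofer capacity of $E(a)$, and by \cite{EH} we have $c_B(a)\ge e_n(a)$. We show that the very next capacity gives an upper bound.

\begin{thm}\label{thm:EH}
Let $a_1\le\dots\le a_n$, so that $V_B(a)=(a_1\cdots a_n)^{1/n}$.
\begin{itemize}
\item[{\rm (i)}] If $n=3$, then for every ellipsoid
$$
\max\{V_B(a),\,e_3(a)\}\ \le\ c_B(a)\ \le\ \max\{V_B(a),\,e_4(a)\}.
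$$
\item[{\rm (ii)}] For every $n\ge2$,
$$
\max\{V_B(a),\,e_n(a)\}\ \le\ c_B(a)\ \le\ \max\{V_B(a),\,e_{n+1}(a),\,a_{n-1}\}.
$$
\end{itemize}
\end{thm}

In dimension six, this decides whether $E(a)$ embeds in $\la B$ unless $e_3(a)<\la\le e_4(a)$. Since $e_4(a)\le\min(4a_1,2a_2)$, we obtain for instance the following exact values.

\begin{cor}
Let $n=3$. If $a_2a_3\ge 64\,a_1^2$ or $a_1a_3\ge 8\,a_2^2$, then $c_B(a)=V_B(a)$. Further, $c_B(1,3,z)=\max\{3,(3z)^{1/3}\}$ for all $z\ge3$.
\end{cor}

\begin{rmk}[Earlier work]\label{rmk:credit}
Siegel and Yao~\cite{SY} conjectured that, in dimension at least six, packings of a ball by balls are obstructed only by volume and by Gromov's two-ball inequality. We recall a proof being announced in a preprint of OpenAI~\cite{OAI}, which we cite from memory. As we remember it, that proof rearranges convex functions and absorbs the result in a handle of a curve of positive genus. This is the scheme of \S\ref{sec:shake} and \S\ref{ss:wind}. We claim no priority for it, nor for the case of round balls in Theorem~\ref{thm:pack} below, and we give full proofs of everything that we use from it.

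Punctured tori were first used to build embeddings by Guth~\cite{Guth}; see also \cite{HK}. The passage from leading terms of polynomials to toric K\"ahler metrics follows ideas of Witt Nystr\"om~\cite{WN} and Kaveh~\cite{Kav}. To our knowledge, the general criterion of Theorem~\ref{thm:crit} and the resulting theorems on ellipsoids are new. \hfill$\er$
\end{rmk}

We do not settle the following questions.

\medskip
$\bullet$ What happens in the critical range $e_n(a)<\la\le e_{n+1}(a)$? When $n=2$ this range contains the Fibonacci stairs, so one should expect a complicated answer.

$\bullet$ Can the term $a_{n-1}$ be dropped from Theorem~\ref{thm:EH}~(ii) when $n\ge4$?

$\bullet$ Is there a version of Theorem~\ref{thm:EH} for embeddings of one ellipsoid in another? This would be a substitute, up to one index, for the four-dimensional theorem of McDuff~\cite{Mc}.

\subsection{Main results}\label{ss:main}

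We now state the criterion from which these theorems follow. Throughout, $n\ge2$ and $m=n-1$. On $\C^m$ we use the moment map $\mu(w)=(\pi|w_1|^2,\dots,\pi|w_m|^2)=:x$ and angles $\vartheta_i\in\R/\Z$, so that the standard form is $\om_0=\sum dx_i\wedge d\vartheta_i$. We use the same notation on $\C^n$. An embedding of a compact set always means an embedding of some neighborhood of it.

\begin{itemize}
\item A {\bf corner} is a compact convex set $\Om\subset\R^n_{\ge0}$ with nonempty interior that is {\bf down-closed}: if $x\in\Om$ and $0\le y_i\le x_i$ for all $i$, then $y\in\Om$. We write $\Om^\circ:=\bigcup_{t<1}t\Om$. The {\bf convex toric domain} $X_\Om:=\mu^{-1}(\Om^\circ)$ has volume $|\Om|$.

\item If $h:\R^m_{\ge0}\to[0,\infty)$ is continuous and convex with compact support, the {\bf concave toric domain}
$$
Y_h:=\{(w,\xi)\in\C^m\times\C\ |\ \mu(w)\in\supp h,\ \pi|\xi|^2\le h(\mu(w))\}
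$$
has volume $\int h$. We call $\supp h$ its {\bf base}. The ellipsoid $E(a)$ is the case $h(x)=a_n\max(0,1-\sum_{i\le m} x_i/a_i)$.

\item For a compact convex set $Z\subset\R^m_{\ge0}$, let $S_iZ$ be obtained by sliding each chord of $Z$ parallel to the $i$th axis until it starts on the hyperplane $x_i=0$. The {\bf shake} of $Z$ is $SZ:=S_m\cdots S_1Z$.

\item For a nonconstant polynomial $f$ on $\C^n$, let $\deg_\Om f$ be the least $s$ such that all exponents of $f$ lie in $s\Om$. When $X_\Om=B$, this is the usual degree.
\end{itemize}

\begin{definition}
A {\bf chart of positive genus} is a pair of polynomial maps $\Pi:\C^n\to\C^n$ and $w:\C^n\to\C^m$ such that
\begin{itemize}
\item[-] $w$ is a submersion along $C:=w^{-1}(0)$, and $C$ is a connected curve of positive genus;
\item[-] $\Pi$ is injective on $\{w_1\cdots w_m\ne0\}$.
\end{itemize}
For a polynomial $f\ne0$, we write $\nu(f)\in\Z^m_{\ge0}$ for the lexicographically smallest exponent in the expansion of $f\circ\Pi$ in powers of $w$ along $C$.
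\end{definition}

\begin{thm}\label{thm:crit}
Let $\Om\subset\R^n_{\ge0}$ be a corner, and fix a chart of positive genus. Let $f_1,\dots,f_N$ be nonconstant polynomials such that the convex hull $\De$ of $0$ and the points $\nu(f_j)/\deg_\Om f_j$ has nonempty interior. Then a finite disjoint union of concave toric domains with bases in $(S\De)^\circ$ embeds symplectically in $X_\Om$, provided that its volume is less than $|\Om|$.
\end{thm}

The proof is completed in \S\ref{ss:proof}. The simplest case has $\Pi={\rm id}$ and $f_i=w_i$, so that $\De=S\De$ is a simplex.

\begin{cor}\label{cor:ci}
Suppose that polynomials $f_1,\dots,f_m$ cut out, transversally, a connected curve of positive genus in $\C^n$. Then a finite disjoint union of ellipsoids $E(a)$, each satisfying $a_i\deg_\Om f_i<1$ for $i\le m$, embeds in $X_\Om$, provided that its volume is less than $|\Om|$.
\end{cor}

This explains why dimension four is special: a smooth intersection of $n-1$ quadrics in $\C P^n$ has positive genus exactly when $n\ge3$. Theorem~\ref{thm:EH}~(i) needs more than Corollary~\ref{cor:ci}. When two axes of the ellipsoid are longer than the ball, we use an elliptic curve that is contracted by $\Pi$.

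Because the criterion allows several domains at once, it also solves the following packing problem, of which Theorem~\ref{thm:Hb} may be viewed as a two-component model.

\begin{thm}\label{thm:pack}
Let $n\ge3$ and $0<r_j\le l_j$ for $j=1,\dots,N$. The disjoint union of the ellipsoids $E(r_j,\dots,r_j,l_j)$ embeds in $B$ if and only if
$$
\sum_j r_j^{\,n-1}l_j<1,\qquad \min(l_j,2r_j)<1\ \ \forall j,\qquad r_i+r_j<1\ \ \forall\, i\ne j.
$$
\end{thm}

The paper is organized as follows. In \S\ref{sec:shake} we realize the shaking of convex functions by Hamiltonian diffeomorphisms. In \S\ref{sec:handle} we use this to fill toric bundles over a surface of positive genus. In \S\ref{sec:poly} we show that such a bundle occupies almost all of $X_\Om$. The applications are proved in \S\ref{sec:cap}.

\section{Shaking convex functions}\label{sec:shake}

We first record the elementary properties of shaking, and then realize it symplectically. The outcome is Proposition~\ref{prop:compare}, which writes a concave function of positive mean as a coboundary plus something positive.

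\subsection{Basic properties}

Write $x=(x',t)$, where $t=x_i$ and $x'$ denotes the other coordinates. Then
$$
S_iZ=\{(x',t)\ |\ t\ge0,\ \text{ and } (x',s),\,(x',s+t)\in Z\text{ for some }s\}.
$$
This set is compact and convex, and has the same volume as $Z$. It is down-closed in the $i$th direction, and in every direction in which $Z$ is. Hence $SZ$ is down-closed, and $SZ=Z$ if $Z$ is down-closed. The operation $S$ preserves inclusions and commutes with dilations.

A {\bf strict corner} is a polytope $\De=\{x\in\R^m_{\ge0}\ |\ \langle u_k,x\rangle\le1\ \forall k\}$ in which all entries of all the vectors $u_k$ are positive. Every corner is exhausted from inside by strict corners. For a continuous convex function $K$ on a strict corner $\De$, define
$$
S_iK(x',t):=\min\bigl\{\max\bigl(K(x',s),K(x',s+t)\bigr)\ \big|\ s\ge0,\ (x',s+t)\in\De\bigr\},
$$
and $SK:=S_m\cdots S_1K$.

\begin{lemma}\label{lem:basic}
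\begin{itemize}
\item[{\rm (i)}] $S_iK$ is continuous and convex, and $\{S_iK\le c\}=S_i\{K\le c\}$ for all $c$.
\item[{\rm (ii)}] $\|S_iK-S_iK'\|_\infty\le\|K-K'\|_\infty$.
\item[{\rm (iii)}] $\int SK=\int K$, $\ SK\le\max K$, and $SK(0)=\min K$.
\end{itemize}
\end{lemma}

\begin{proof}
The formula for the sublevel sets and (ii) are immediate from the definition. The function $S_iK$ is a partial minimum of a convex function, hence convex. It is lower semicontinuous because its sublevel sets are closed, and a convex function on a polytope is upper semicontinuous \cite[Thm.10.2]{Rock}. This proves (i). Claim (iii) follows, since $S\{K\le c\}$ is down-closed and has the same volume as $\{K\le c\}$.
\end{proof}

\subsection{Hamiltonian realization}

From now on, functions on $\De$ are also regarded as functions on $X_\De$, by composition with $\mu$. We write $\Ham$ for the group of compactly supported Hamiltonian diffeomorphisms.

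\begin{lemma}\label{lem:real}
Let $K$ be continuous and convex on a strict corner $\De$, and let $\de>0$. Then there is $\phi\in\Ham(X_\De)$ such that $K\circ\phi\le SK+\de$ on $X_\De$.
\end{lemma}

\begin{proof}
It suffices to treat one operation $S_i$, and then compose the resulting maps. By Lemma~\ref{lem:basic}~(ii) we may assume that $K$ is the restriction of a smooth convex function on $\R^m$. Let $[0,\ell(x')]$ be the chord of $\De$ over $x'$, and put $k(t)=K(x',t)$ and $k^*(t)=S_iK(x',t)$. Then $k^*$ is nondecreasing, is Lipschitz uniformly in $x'$, and satisfies $k^*(\ell)=\max k$. Extend it by this constant for $t>\ell$.

Fix a large integer $N$ and put $\eta=1/N$. The constants in $O(\eta)$ below depend only on $K$ and $\De$. On the compact convex set $P=\{x'\,|\,\ell(x')\ge\eta\}$, which contains $0$, choose a smooth function $\tilde\ell$ with $\ell-\eta/2<\tilde\ell<\ell$.

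For $x'\in P$, consider the open disc of area $\tilde\ell(x')$ in the $w_i$-plane. Removing a radius identifies it with the square of points $(\vartheta_i,y)\in(0,1)^2$, where $y=t/\tilde\ell$. Choose a smooth proper function $\beta:(0,1)\to(0,\infty)$ with $\beta''>0$ and with $\beta<\eta$ on $[\eta,1-\eta]$. Then
$$
u_{x'}(\vartheta_i,y):=k(\tilde\ell y)+\beta(\vartheta_i)+\beta(y)
$$
is proper and has positive definite Hessian. For $1\le j<N$, let $U_j(x')$ be its sublevel set of area $j/N$ in the square. These are nested smooth closed discs that depend smoothly on $x'$.

For $\tau\le\ell$, the interval $\{k\le k^*(\tau)\}$ has length at least $\tau$. So the part of $[\eta,1-\eta]^2$ on which $k\le k^*(\tau)$ has area at least $(\tau-\eta/2)/\tilde\ell-4\eta$, and on this part $u_{x'}\le k^*(\tau)+2\eta$. Since $k\le u_{x'}$, we conclude that
\begin{equation}\label{eq:Uj}
k\le k^*(\tilde\ell j/N)+O(\eta)\qquad\text{on }U_j(x').
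\end{equation}
(If the required $\tau$ exceeds $\ell$, this holds because $k\le k^*(\ell)$.)

Rescale all the discs to have area $1$. By contracting $P$ to $0$, and then moving the single configuration $\{\partial U_j(0)\}$ to concentric circles, we obtain isotopies from the concentric circles of areas $j/N$ to the circles $\partial U_j(x')$. These isotopies depend smoothly on $x'$, and keep the circles disjoint and the enclosed areas constant. Hence they are generated by compactly supported time-dependent Hamiltonians $F_{x'}$ that depend smoothly on $x'$.

Scale back, and multiply $F_{x'}$ by a cutoff function of $x'$ that equals $1$ where $\ell\ge2\eta$ and is supported where $\ell>\eta$. Because $\De$ is strict, the result is a compactly supported Hamiltonian on $X_\De$. Its time-one map $\phi$ preserves $x'$. Where $\ell\ge2\eta$, it takes the disc $\{t\le\tilde\ell j/N\}$ in the $w_i$-plane to $U_j(x')$.

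By \eqref{eq:Uj}, we have $K\circ\phi\le S_iK+O(\eta)$ at all points with $\ell\ge2\eta$ and $t\le\tilde\ell(1-\eta)$. At the remaining points $\ell-t=O(\eta)$, so that $k^*(t)\ge\max k-O(\eta)$ and the same inequality holds.
\end{proof}

\subsection{The comparison function}

\begin{prop}\label{prop:compare}
Let $H$ be a continuous concave function on a strict corner $\De$. Suppose that $\int_\De H>0$, and that $H>0$ on $\De\smallsetminus\De^\circ$. Then there are a continuous function $K$ on $\De$, a map $\phi\in\Ham(X_\De)$ and $\de>0$ such that
$$
K\circ\phi+\de\le K+H\qquad\text{on }X_\De.
$$
\end{prop}

\begin{proof}
For $0<\eps<1$, the map $K\mapsto(1-\eps)SK-H$ is a contraction of the complete metric space of continuous convex functions on $\De$. Let $K$ be its fixed point, so that
\begin{equation}\label{eq:fix}
K+H=(1-\eps)SK.
\end{equation}
Denote mean values over $\De$ by a bar. Integrating \eqref{eq:fix} gives $\overline K=-\overline H/\eps$.

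We claim that $M:=\max K$ is negative when $\eps$ is small. The maximum is attained at a vertex $v$ of $\De$. If $v\ne0$, then $v\notin\De^\circ$, and \eqref{eq:fix} gives $M+H(v)\le(1-\eps)M$. Thus $M<0$. If $v=0$, then Lemma~\ref{lem:basic}~(iii) gives
$$
M=(1-\eps)\min K-H(0)\le-\frac{1-\eps}{\eps}\,\overline H-H(0),
$$
which is negative for small $\eps$. This proves the claim.

Since $SK\le M<0$, we get $K+H\ge SK+\eps|M|$. Now apply Lemma~\ref{lem:real} with $\de=\eps|M|/2$.
\end{proof}

\section{Toric bundles over a surface with a handle}\label{sec:handle}

In this section we show that, over a surface of positive genus, it does not matter how the volume of a toric bundle is distributed among the levels of the moment map.

\subsection{Toric bundles}

Let $U$ be relatively open in $\R^m_{\ge0}$. A {\bf toric bundle} over $U$ is given by a compact connected oriented surface $\Si$ with nonempty boundary, and a smooth family $\la=(\la_x)_{x\in U}$ of $1$-forms on $\Si$ with $d\la_x>0$. Regard $\la$ as a $1$-form on $\Si\times\mu^{-1}(U)$, and put
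$$
M(\Si,\la):=\bigl(\Si\times\mu^{-1}(U),\ \om_0+d\la\bigr).
$$
The top power of this form is $(m+1)\,d\la_x\wedge\om_0^m$, so it is symplectic. The {\bf area function} of the bundle is $A(x):=\int_\Si d\la_x$. By a bundle over a compact set we mean one over a neighborhood of that set.

\begin{lemma}\label{lem:normal}
Let $(\Si,\la)$ and $(\Si',\la')$ be toric bundles over $U$ whose area functions satisfy $A'<A$. If $\Si$ has positive genus and $\Si'$ is a torus with one hole, then $M(\Si',\la')\se M(\Si,\la)$.
\end{lemma}

\begin{proof}
Embed $\Si'$ in the interior of $\Si$, preserving orientation. The closure $N$ of its complement is connected. Choose a smooth family $\la''_x$ on $\Si$ that equals $\la'_x$ on $\Si'$ and $\la_x$ near $\partial\Si$.

For each $x$, the form $d\la''_x$ is positive near $\partial N$, and its integral over $N$ is $A(x)-A'(x)>0$. So we can make it positive by adding to $\la_x''$ a $1$-form with compact support in $\intt N$. The same correction works for nearby $x$, and positivity is a convex condition. Using a partition of unity on $U$, we may therefore assume that $d\la''_x>0$ for all $x$.

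Now apply Moser's argument to the symplectic forms given by $(1-t)\la+t\la''$. The Moser vector field vanishes near $\partial\Si$. It is tangent to the compact level sets of $x$, because $\la''-\la$ vanishes on the orbits of the torus. Hence it is complete, and $M(\Si,\la)\cong M(\Si,\la'')\supset M(\Si',\la')$.
\end{proof}

\subsection{Winding around the handle}\label{ss:wind}

We use the following standard fact; see \cite{Tr} and \cite[Lem.3.1.5]{Sch}. For every $\eta\in(0,1)$, every closed disc $\{\pi|\xi|^2\le c\}$ has an area-preserving embedding
\begin{equation}\label{eq:planar}
\xi\mapsto(\theta,s)\in(0,1-\eta)\times(0,\infty)\qquad\text{with}\quad s\le\frac{\pi|\xi|^2}{1-\eta}+\eta.
\end{equation}

\begin{prop}\label{prop:wind}
Let $g>0$ be continuous and concave on a strict corner $\De$. Let $(\Si,\la)$ be a toric bundle over $\De$, where $\Si$ has positive genus and $A>g$. Let $Y_{h_1},\dots,Y_{h_N}$ be concave toric domains with bases in $\De^\circ$ and $\sum_j\int h_j<\int_\De g$. Then $\bigsqcup_jY_{h_j}\se M(\Si,\la)$.
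\end{prop}

\begin{proof}
Put $h=\sum h_j$. The function $H=g-h$ satisfies the hypotheses of Proposition~\ref{prop:compare}; let $K,\phi,\de$ be as given there. Choose $\eta\in(0,1/8)$ and smooth functions $L,\tilde h_j$ on $\De$ such that
$$
|L-(K+H)|<\frac\de4,\qquad \tilde h_j>\frac{h_j}{1-\eta}+\eta,\qquad \tilde h:=\sum_j\tilde h_j<h+\frac\de4 .
$$
Then $L\ge K\circ\phi+3\de/4$, while $L+\tilde h-g\le K+\de/2$. Hence
\begin{equation}\label{eq:key}
L+g\circ\phi\ \ge\ (L+\tilde h)\circ\phi\qquad\text{on }X_\De.
\end{equation}
Choose also $\eps>0$ and a smooth function $G>0$ on $\De$ with $g\le G+\eps<A$.

\medskip\noindent{\bf Step 1:} {\it A model for the bundle.}
Give the torus $(\R/\Z)^2$ coordinates $(\theta,\si)$, and put $I=(0,1-\eta)$. Let $\Si'$ be the complement of an open disc that contains the segment $\{1-\eta/2\}\times[\frac14,\frac34]$, and whose closure misses the two annuli $\bar I\times\R/\Z$ and $\R/\Z\times[-\eta,\eta]$. Then $\theta$ lifts to a real coordinate on the part of $\Si'$ where $\si\in[\frac14,\frac34]$, with its usual values on $I$.

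Let $\la_0$ be a primitive of $\eps\,d\si\wedge d\theta$ on $\Si'$. Let $r:[0,1]\to[0,1]$ be smooth and nondecreasing, with $r'$ supported in $(\frac14,\frac34)$, $r(0)=0$ and $r(1)=1$. The forms
$$
\la'_x:=\la_0-\theta\,G(x)\,r'(\si)\,d\si
$$
define a toric bundle whose area function is less than $G+\eps$. By Lemma~\ref{lem:normal}, it suffices to embed the domains in $(\Si'\times X_\De,\ \om_0+d\la')$.

\medskip\noindent{\bf Step 2:} {\it Inserting $\phi$.}
Let $\phi_\si$, $\si\in[0,1]$, be a compactly supported Hamiltonian isotopy of $X_\De$ that equals the identity for $\si\le1-\eta$ and equals $\phi$ for $\si$ near $1$. The map $(\si,w)\mapsto\phi_\si(w)$ pulls $\om_0$ back to $\om_0+d(F\,d\si)$, for some function $F(\si,w)$ with compact support in $[1-\eta,1)\times X_\De$.

The form $F\,d\si$ is defined on all of $\Si'\times X_\De$, and has compact support in the interior, because the circles $\{\si=\text{const}\}$ with $|\si|\le\eta$ lie in $\intt\Si'$. On its support,
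$$
\om_t:=\om_0+d\la'+t\,d(F\,d\si)=\om_0+\eps\,d\si\wedge d\theta+t\,dF\wedge d\si .
$$
Since $F$ does not depend on $\theta$, the top power of $\om_t$ does not depend on $t$. By Moser's argument, we may replace $\om_0+d\la'$ by $\om_1$.

\medskip\noindent{\bf Step 3:} {\it Unrolling the annulus $I\times\R/\Z$.}
Consider $W:=I\times\R\times X_\De$, with coordinates $(\theta,s,w)$ and form $ds\wedge d\theta+\om_0$. For a smooth function $u$ on $\De$, let $R^u_\tau$ be the map $\vartheta\mapsto\vartheta-\tau\nabla u(x)$ of $X_\De$. Then
$$
T_u(\theta,s,w):=\bigl(\theta,\ s+u(w),\ R^u_\theta w\bigr)
$$
is a symplectomorphism of $W$ that preserves $x$. Put $T(\theta,s,w):=T_G(\theta,s+\eps,\phi(w))$.

Define $\Theta:I\times[0,1]\times X_\De\to W$ by
$$
\Theta(\theta,\si,w):=\Bigl(\theta,\ \eps\si+r(\si)G(w'),\ R^G_{\theta r(\si)}w'\Bigr),\qquad w':=\phi_\si(w).
$$
For $\si\le1-\eta$ we have $w'=w$, and the form of $W$ pulls back to
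$$
\om_0+(\eps+Gr')\,d\si\wedge d\theta-\theta r'\,dG\wedge d\si=\om_0+d\la'.
$$
For $\si\ge1-\eta$ we have $\Theta=T_G(\theta,\eps\si,\phi_\si(w))$, and the pullback is $\om_0+\eps\,d\si\wedge d\theta+d(F\,d\si)$. In both cases it equals $\om_1$.

The map $\Theta$ is a diffeomorphism onto the slab $\{0\le s\le\eps+G\}$, which is a fundamental domain for $T$. It equals $(\theta,\eps\si,w)$ near $\si=0$, and $T(\theta,\eps(\si-1),w)$ near $\si=1$. Therefore $(I\times\R/\Z\times X_\De,\ \om_1)$ is symplectomorphic to the quotient $W/T$.

\medskip\noindent{\bf Step 4:} {\it The embedding.}
Since $G+\eps\ge g$, inequality \eqref{eq:key} shows that $T$ takes $\{s>L\}$ into $\{s>L+\tilde h\}$. As $\tilde h>0$, so do all positive powers of $T$. Hence the open set $\{L<s<L+\tilde h\}$ injects into $W/T$.

With $L_j:=L+\sum_{i<j}\tilde h_i$, this set contains the disjoint sets
$$
\{L_j<s<L_j+\tilde h_j\}=T_{L_j}\bigl(\{0<s<\tilde h_j\}\bigr).
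$$
Finally, \eqref{eq:planar} embeds $Y_{h_j}$ in $\{0<s<\tilde h_j\}$.
\end{proof}

\subsection{General fibers}

The bundles that arise in \S\ref{sec:poly} are not defined over corners. One more shake corrects this.

\begin{prop}\label{prop:general}
Let $g$ be a concave function on $\R^m$ that is positive somewhere, and such that $P:=\{g\ge0\}$ is a compact subset of $\R^m_{>0}$. Let $(\Si,\la)$ be a toric bundle over $P$, where $\Si$ has positive genus and $A>g$. Then a finite disjoint union of concave toric domains with bases in $(SP)^\circ$ and volume less than $\int_Pg$ embeds in $M(\Si,\la)$.
\end{prop}

\begin{proof}
Choose a strict corner $\De_0$ with $P\subset\De_0^\circ$, and put $g^*:=-S(-g)$ on $\De_0$. By Lemma~\ref{lem:basic}, $g^*$ is concave, $\{g^*\ge0\}=SP$, and $\int_{SP}g^*=\int_Pg$. Since $g^*(0)=\max g>0$, the function $g^*$ is positive on $(SP)^\circ$.

So there are a strict corner $\De\subset(SP)^\circ$ and $\de>0$ with the following properties: all the bases lie in $\De^\circ$, we have $g^*>3\de$ on $\De$, and the volume of the domains is less than $\int_\De(g^*-2\de)$. By Lemma~\ref{lem:real}, there is $\phi\in\Ham(X_{\De_0})$ with $g\circ\phi\ge g^*-\de$. Choose $\eps>0$ and smooth functions $G$ near $P$ and $G^*$ near $\De$ such that
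$$
g<G,\qquad G+\eps<A,\qquad g^*-2\de<G^*<g^*-\de .
$$

Let $\hat\Si$ be the union of a one-holed torus $\Si_1$ of area $\eps$ and a half-strip $[0,1]\times[0,\infty)$ with area form $ds\wedge d\theta$, attached along $\{s=0\}$ to an arc of $\partial\Si_1$. For a positive function $u$ on a subset $U\subset\R^m_{\ge0}$, let $M(u)$ be the following subset of the symplectic product $\hat\Si\times\mu^{-1}(U)$:
$$
M(u):=\bigl(\Si_1\times\mu^{-1}(U)\bigr)\cup\{0\le s\le u(x)\}.
$$
When $u$ is smooth, $M(u)$ is a toric bundle over a one-holed torus, with area function $u+\eps$. To see this, write $s=s_x(\si)$ for a smooth family of diffeomorphisms $s_x:[0,1]\to[0,u(x)]$ equal to the identity near $0$. The $1$-forms are then a fixed primitive plus $(s_x(\si)-\si)\,d\theta$.

By Lemma~\ref{lem:normal}, the bundle $M(G)$ over $\{g>0\}$ embeds in $M(\Si,\la)$. Over a neighborhood of $\De$ we have $g\circ\phi>G^*>0$, so ${\rm id}\times\phi$ embeds $M(G^*)$ in $M(G)$. Now apply Proposition~\ref{prop:wind} to $M(G^*)$ and the concave function $g^*-2\de$.
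\end{proof}

\section{From polynomials to toric bundles}\label{sec:poly}

This section proves Theorem~\ref{thm:crit}. We degenerate a K\"ahler form on $\C^n$ to a toric bundle over the curve $C$, and check by counting polynomials that almost no volume is lost.

We normalize $d^c$ so that $d^c\log|w_i|^2=d\vartheta_i$. Then $dd^c\log(1+|\xi|^2)$ has total area $1$ on $\C$. Let $\mathcal P_k$ be the space of polynomials on $\C^n$ with exponents in $k\Om$. We always take $k$ so large that $\mathcal P_k$ contains the coordinate functions.

\subsection{K\"ahler potentials}

\begin{lemma}\label{lem:pot}
Let $(f_\alpha)$ be any basis of $\mathcal P_k$, and put $\varphi:=\frac1k\log\sum_\alpha|f_\alpha|^2$. Then for each $\eps>0$, every compact subset of $(\C^n,dd^c\varphi)$ embeds symplectically in $X_{(1+\eps)\Om}$.
\end{lemma}

\begin{proof}
Since $\mathcal P_k$ contains $1,\zeta_1,\dots,\zeta_n$, the function $\varphi$ is smooth and strictly plurisubharmonic. The same is true of
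$$
\varphi_0:=\frac1k\log\sum_{\alpha\in k\Om\cap\Z^n}|\zeta^\alpha|^2+\eps'\log(1+|\zeta|^2).
$$
The form $dd^c\varphi_0$ is torus invariant, and its moment map is the gradient of $\varphi_0$ in the variables $\log|\zeta_i|^2$. For small $\eps'>0$ this map takes values in $(1+\eps/2)\Om$. So action-angle coordinates embed $(\C^n,dd^c\varphi_0)$ in $X_{(1+\eps)\Om}$.

Because $\eps'>0$, we have $\varphi_0-\varphi\to+\infty$ at infinity. For a large constant $c$, the regularized maximum $\tilde\varphi$ of $\varphi$ and $\varphi_0-c$ is therefore a smooth strictly plurisubharmonic function that equals $\varphi$ near the given compact set, and equals $\varphi_0-c$ outside a larger one. Moser's argument along the linear path shows that $(\C^n,dd^c\tilde\varphi)\cong(\C^n,dd^c\varphi_0)$.
\end{proof}

\subsection{Leading terms}

Fix a chart of positive genus. Since $C$ is Stein, some neighborhood of it retracts holomorphically onto $C$, by the Docquier--Grauert theorem \cite[\S3.3]{For}. Together with $w$, this retraction identifies a neighborhood of $C$ in $\C^n$ with a neighborhood of $C\times\{0\}$ in $C\times\C^m$. In these coordinates $(y,w)$ we have
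$$
f\circ\Pi=\psi(y)\,w^{\nu(f)}+\text{lexicographically higher terms}.
$$
The {\bf leading coefficient} $\psi$ is a rational function on $C$, since it is obtained by successively dividing by a power of $w_i$ and restricting to $w_i=0$.

For $\alpha\in\Z^m_{\ge0}$, let $W_{k,\alpha}$ be the vector space consisting of $0$ and the leading coefficients of those $f\in\mathcal P_k$ with $\nu(f)=\alpha$. Then $\dim\mathcal P_k=\sum_\alpha\dim W_{k,\alpha}$. Let $\Gamma_k\subset\R^m\times\R$ be the convex hull of the points
$$
\tfrac1k(\alpha,j),\qquad j\in\Z,\quad 0\le j<\dim W_{k,\alpha}.
$$
This polytope is the region between $0$ and the graph of a concave piecewise linear function $g_k\ge0$ on a polytope $\De_k\subset\R^m_{\ge0}$.

\begin{lemma}\label{lem:count}
Let $\De$ be as in Theorem~\ref{thm:crit}, and let $0<\eps<1$. There are arbitrarily large $k$ such that $\De_k\supset(1-\eps)\De$ and $|\Gamma_k|>(1-\eps)|\Om|$.
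\end{lemma}

\begin{proof}
The space $\mathcal P_k$ contains $1$ and $f_j^{\,l}$, where $l=\lfloor k/\deg_\Om f_j\rfloor$. This gives the first claim for all large $k$.

Since $\Pi$ is birational, every polynomial on its source is a quotient of two polynomials pulled back by $\Pi$. Apply this to each $w_i$, and to a coordinate function that is not constant on $C$. We find $k_0$ such that $\De_{k_0}$ has nonempty interior and some $W_{k_0,\alpha}$ has dimension at least $2$. Hence $\Gamma_{k_0}$ has nonempty interior.

The space $W_{lk_0,l\alpha}$ contains all products of $l$ elements of $W_{k_0,\alpha}$. By considering orders of vanishing at a point of $C$, we get $\dim W_{lk_0,l\alpha}-1\ge l(\dim W_{k_0,\alpha}-1)$. So $\Gamma_k\supset\Gamma_{k_0}$ whenever $k_0$ divides $k$.

Choose $c$ so that $c\,\Gamma_{k_0}$ contains a unit cube. The polytope $k\Gamma_k$ contains at least $\dim\mathcal P_k$ lattice points. The unit cubes centered at these points lie in a translate of $k\Gamma_k+c\,\Gamma_k=(k+c)\Gamma_k$. Therefore $\dim\mathcal P_k\le(k+c)^n|\Gamma_k|$. Since $\dim\mathcal P_k=k^n|\Om|+o(k^n)$, the second claim follows.
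\end{proof}

Now fix $k$ such that $\Gamma_k$ has nonempty interior. Choose a basis $(f_{\alpha,j})$ of $\mathcal P_k$ with $\nu(f_{\alpha,j})=\alpha$, whose leading coefficients $\psi_{\alpha,j}$ form a basis of $W_{k,\alpha}$ for each $\alpha$. Put $\|\psi_\alpha\|^2:=\sum_j|\psi_{\alpha,j}|^2$ and $\rho_i:=\log|w_i|^2$, and define
$$
\Phi(y,\rho):=\frac1k\log\sum_\alpha\|\psi_\alpha(y)\|^2e^{\langle\alpha,\rho\rangle}.
$$
Remove from $C$ the zeros and poles of all the $\psi_{\alpha,j}$, and the critical points of one nonconstant ratio $\psi_{\alpha,j}/\psi_{\alpha,j'}$. Call the result $C^*$. The functions $\psi_{\alpha,j}w^\alpha$ then immerse $C^*\times(\C^*)^m$ in projective space, so $dd^c\Phi$ is a K\"ahler form there.

\begin{lemma}\label{lem:model}
There is a smooth family of $1$-forms $(\la_x)_{x\in\intt\De_k}$ on $C^*$, with $d\la_x>0$ and $\int_{C^*}d\la_x\ge g_k(x)$, such that
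$$
\bigl(C^*\times(\C^*)^m,\ dd^c\Phi\bigr)\ \cong\ \bigl(C^*\times\mu^{-1}(\intt\De_k),\ \om_0+d\la\bigr).
$$
\end{lemma}

\begin{proof}
For each $y$, the function $\Phi(y,\cdot)$ has positive definite Hessian, and $\rho\mapsto x:=\nabla_\rho\Phi$ is a diffeomorphism onto $\intt\De_k$. Put
$$
\Phi_x(y):=\min_\rho\bigl(\Phi(y,\rho)-\langle x,\rho\rangle\bigr),\qquad \la_x:=d^c\Phi_x .
$$
In the coordinates $(y,x,\vartheta)$ we have $d^c\Phi=\sum x_i\,d\vartheta_i+\la_x$. This gives the isomorphism. We have $d\la_x>0$ because $dd^c\Phi$ is K\"ahler.

Now fix $x$. By the definition of $\Gamma_k$, there are weights $\tau_\alpha\ge0$ with sum $1$ such that
$$
x=\frac1k\sum_\alpha\tau_\alpha\,\alpha,\qquad g_k(x)\le\frac1k\sum_\alpha\tau_\alpha(\dim W_{k,\alpha}-1).
$$
For each $\alpha$ we have $k\Phi\ge\log\|\psi_\alpha\|^2+\langle\alpha,\rho\rangle$. Averaging with the weights $\tau_\alpha$ gives
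$$
\Phi_x\ \ge\ \Psi:=\frac1k\sum_\alpha\tau_\alpha\log\|\psi_\alpha\|^2 .
$$

The curve $C^*$ is a compact Riemann surface with finitely many punctures. Let $u$ be a smooth subharmonic function on it. In a local coordinate $\xi$ at a puncture, the average of $u$ over circles is a convex function of $-\log|\xi|^2$. By Stokes' theorem, $\int dd^cu$ is the sum over the punctures of the limiting slopes of these functions. These slopes are monotone in $u$. Hence $\int dd^c\Phi_x\ge\int dd^c\Psi$.

Finally, $\int dd^c\log\|\psi_\alpha\|^2$ is the degree of a map from the compactified curve to the projective space of dimension $\dim W_{k,\alpha}-1$, whose image lies in no hyperplane. So it is at least $\dim W_{k,\alpha}-1$, and $\int dd^c\Psi\ge g_k(x)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:crit}}\label{ss:proof}

Let $Y$ be the given disjoint union. The hypotheses are open under scaling. So it suffices to embed $Y$ in $X_{(1+\eps)\Om}$ for each $\eps>0$, and to apply this to a slight enlargement of $Y$.

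By Lemma~\ref{lem:count}, we may fix $k$ such that the bases lie in $(S\De_k)^\circ$ and the volume of $Y$ is less than $|\Gamma_k|=\int_{\De_k}g_k$. Extend $g_k$ to $\R^m$ as a minimum of affine functions. Let $\ell$ be the minimum of affine functions that define the facets of $\De_k$, so that $\intt\De_k=\{\ell>0\}$. For small $\eta>0$ put
$$
g:=\min\Bigl(g_k-\eta,\ \frac{\ell-\eta}\eta\Bigr),\qquad P:=\{g\ge0\}\subset\intt\De_k .
$$
As $\eta\to0$, the sets $P$ exhaust $\intt\De_k$, and $\int_Pg\to|\Gamma_k|$. In particular, for each $t<1$ they eventually contain a translate of $t\De_k$, so that $SP\supset t\,S\De_k$. Fix $\eta$ so small that the bases lie in $(SP)^\circ$ and the volume of $Y$ is less than $\int_Pg$.

By Lemma~\ref{lem:model} and the compactness of $P$, we may remove small discs around the punctures of $C^*$ to get a compact surface $\Si$ of positive genus with $\int_\Si d\la_x>g(x)$ for all $x\in P$. Proposition~\ref{prop:general} then embeds $Y$ in $(C^*\times(\C^*)^m,\ dd^c\Phi)$.

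It remains to undo the degeneration. Choose integers $\gamma_1\gg\gamma_2\gg\dots\gg\gamma_m>0$ such that $\langle\gamma,\alpha'\rangle>\langle\gamma,\alpha\rangle$ whenever $W_{k,\alpha}\ne0$ and $\alpha'\in\Z^m_{\ge0}$ is lexicographically larger than $\alpha$. For small $t>0$, the map
$$
\iota_t(y,w):=\Pi\bigl(y,\ t^{\gamma_1}w_1,\dots,t^{\gamma_m}w_m\bigr)
$$
is a holomorphic open embedding into $\C^n$ of a fixed neighborhood of the image of $Y$. Put
$$
\varphi_t:=\frac1k\log\sum_{\alpha,j}\bigl|t^{-\langle\gamma,\alpha\rangle}f_{\alpha,j}\bigr|^2 .
$$
As $t\to0$, the functions $t^{-\langle\gamma,\alpha\rangle}f_{\alpha,j}\circ\iota_t$ converge to $\psi_{\alpha,j}w^\alpha$. Hence $\varphi_t\circ\iota_t\to\Phi$ in $C^\infty$ near the image of $Y$. Since $Y$ is compact, Moser's argument shows that $Y$ embeds in $(\C^n,dd^c\varphi_t)$ for small $t$. Lemma~\ref{lem:pot} completes the proof. \qed

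\section{The capacity functions}\label{sec:cap}

We now deduce the remaining theorems. The lower bounds come from volume and from two classical facts.
\begin{itemize}
\item[(a)] If $E(a)\se\la B$, then $e_n(a)<\la$ \cite{EH}.
\item[(b)] Suppose that a class $A$ in a closed symplectic manifold has a nonzero genus zero Gromov--Witten invariant with $r$ point constraints. Then any $r$ disjoint embedded balls have total capacity at most $\om(A)$ \cite{Gr,Lu}. In particular, two disjoint closed balls in $B$ have total capacity less than $1$. Also, by Gromov's nonsqueezing theorem, a ball in $P(b_1,\dots,b_n)$ has capacity at most $b_1$.
\end{itemize}
For the upper bounds, recall that a general complete intersection of degrees $d_1,\dots,d_m$ in $\C P^n$ is a smooth connected curve whose genus satisfies
\begin{equation}\label{eq:genus}
2\,{\rm genus}-2=d_1\cdots d_m\Bigl(\sum_id_i-n-1\Bigr).
\end{equation}
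When $n\ge3$ and all $d_i=2$, the genus is positive and the curve lies in no hyperplane. We fix such a curve $Q$.

\subsection{Hirzebruch manifolds and polydiscs}

\begin{proof}[Proof of Theorem~\ref{thm:Hb}]
In $H_b$, the lines through the blown-up point have area $1-b$, and the general lines have area $1$. Their invariants with one and two point constraints, respectively, equal $1$. Hence (b) gives $c_{H_b}(z)\ge1/(1-b)$.

The ellipsoid $E(1,\dots,1,2)$ contains two disjoint balls of any capacity less than $1$ \cite{Tr}. So (b) also gives $c_{H_b}(z)\ge2$ for $z\ge2$. For $z\le2$, the ellipsoid $E(1,\dots,1,2)$ lies in $\frac2zE(1,\dots,1,z)$, so that $c_{H_b}(z)\ge z$. The third term in the formula is $V_{H_b}(z)$.

Conversely, let $\la$ exceed all three terms. The moment polytope of $H_b$ is the corner
$$
\Om_b=\Bigl\{x\ge0\ \Big|\ \sum_ix_i\le1,\ \ x_1\le1-b\Bigr\},
$$
so that $X_{\Om_b}\subset H_b$, and $X_{\Om_0}=B$. We must embed $E(1/\la,\dots,1/\la,z/\la)$ in $X_{\Om_b}$.

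If $\la\le2$, then $\la>z$ and the inclusion will do. Suppose that $\la>2$. Choose projective coordinates in which $Q$ passes through the point at infinity of the $\zeta_1$-axis. The quadrics $f_1,\dots,f_m$ defining $Q$ then have no term $\zeta_1^2$, so that
$$
\deg_{\Om_b}f_i\le\max\Bigl(2,\ \frac1{1-b}\Bigr)<\la .
$$
Corollary~\ref{cor:ci} gives the embedding.

For the polydisc, the lower bound follows from (b) and volume. For the upper bound, take general polynomials $f_1,\dots,f_m$ of degree at most one in each variable. They have $\deg_\Om f_i=1/b_1$. They cut out a smooth connected curve in $(\C P^1)^n$, which by adjunction has $2\,{\rm genus}-2=(n-3)\,n!\ge0$. Again Corollary~\ref{cor:ci} applies.
\end{proof}

\subsection{General ellipsoids in the ball}

\begin{proof}[Proof of Theorem~\ref{thm:EH}]
The lower bounds follow from (a) and volume. After scaling, it remains to show that $E(a)\se B$ whenever the claimed upper bound is less than $1$. Thus we assume that $a_1\cdots a_n<1$, and that at least $n+1$ multiples of the $a_i$ are less than $1$. We may also assume that $a_n\ge1$, since otherwise $E(a)\subset B$.

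In case (ii), we have $a_{n-1}<1$ as well. For $i\le m$, let $d_i\ge1$ be the number of positive multiples of $a_i$ that are less than $1$. Then $a_id_i<1$ and $\sum d_i\ge n+1$. By \eqref{eq:genus}, general polynomials of degrees $d_1,\dots,d_m$ cut out a curve of positive genus. So Corollary~\ref{cor:ci} proves (ii).

Now let $n=3$. By (ii) we may assume that $a_2\ge1$, and then $4a_1<1$. Put
$$
q:=\max\bigl(3,\ \lfloor a_2\rfloor+1\bigr),\qquad D:=\max(q+1,\ 2q-3).
$$
Then $a_2<q$, and we claim that $a_1<1/D$. If $q=3$, then $D=4$ and this is clear. If $q\ge4$, then
$$
\frac1{a_1}>a_2a_3\ge(q-1)^2\ge2q-3=D .
$$

Consider the maps
$$
\Pi(t,u,v):=(t,\ t^2u,\ t^qv),\qquad w(t,u,v):=(t,\ v^2+v+u^3).
$$
The curve $w^{-1}(0)$ is a smooth affine cubic of genus one, and $\Pi$ is injective where $t\ne0$. So this is a chart of positive genus. The polynomials
$$
f_1:=\zeta_3,\qquad f_2:=\zeta_3^2+\zeta_1^q\zeta_3+\zeta_1^{2q-6}\zeta_2^3
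$$
have degrees $1$ and $D$. They satisfy $f_1\circ\Pi=w_1^{\,q}\,v$ and $f_2\circ\Pi=w_1^{\,2q}w_2$.

Hence the polytope $\De$ of Theorem~\ref{thm:crit} is the triangle with vertices $(0,0)$, $(q,0)$ and $(2q/D,1/D)$. Its horizontal chord at height $x_2$ has length $q(1-Dx_2)$. So $S\De$ is the triangle with vertices $(0,0)$, $(q,0)$ and $(0,1/D)$. The base of $E(a_2,a_1,a_3)$ lies in $(S\De)^\circ$, and Theorem~\ref{thm:crit} proves (i).
\end{proof}

\begin{rmk}
When $q=3$, the surface $\{f_2=0\}$ is a singular quartic with a $\C^*$-action, whose quotient is the elliptic curve $w^{-1}(0)$. Its degree $4$ accounts for the index in $e_4$. Its general $\C^*$-orbit has degree $3$, and this is what allows the middle axis of the ellipsoid to be longer than the ball. \hfill$\er$
\end{rmk}

\subsection{Packings}

\begin{proof}[Proof of Theorem~\ref{thm:pack}]
The three conditions are necessary by volume, (a) and (b), since $e_n(r,\dots,r,l)=\min(l,2r)$. Suppose that they hold. If all $r_j<1/2$, apply Corollary~\ref{cor:ci} to the quadrics defining $Q$.

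Otherwise we may assume that $r_1\ge1/2$. Then $l_1<1$, and $r_j<1-r_1$ for all $j>1$. Embed the first ellipsoid by inclusion. In the integral affine coordinates $y_1=1-\sum_ix_i$ and $y_i=x_i$ for $i\ge2$, the closure of the rest of the moment simplex is the corner
$$
\Om=\Bigl\{y\ge0\ \Big|\ \sum_iy_i\le1,\ \ y_1+\kappa y_n\le1-r_1\Bigr\},\qquad \kappa:=1-\frac{r_1}{l_1}\in[0,\tfrac12).
$$

Choose projective coordinates in which $Q$ passes through the point at infinity of the $\zeta_1$-axis, and is tangent there to the line at infinity of the $(\zeta_1,\zeta_n)$-plane. The quadrics $f_i$ defining $Q$ then have no terms $\zeta_1^2$ or $\zeta_1\zeta_n$. All their exponents $\alpha$ therefore satisfy $\alpha_1+\kappa\alpha_n\le1$ and $\sum\alpha_i\le2\le1/(1-r_1)$. Thus $\deg_\Om f_i\le1/(1-r_1)$, and Corollary~\ref{cor:ci} embeds the remaining ellipsoids in $X_\Om$.

Their image is compact. Applying \eqref{eq:planar} in each coordinate, with $\eta$ small, moves it into $\intt\Om\times(\R/\Z)^n$. By the change of coordinates above, this set is symplectomorphic to an open subset of $B$ that is disjoint from the first ellipsoid.
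\end{proof}

\begin{thebibliography}{MMW}

\bibitem[BHM]{ICERM} M.~Bertozzi, T.~Holm, E.~Maw, D.~McDuff, G.~Mwakyoma, A.~R.~Pires and M.~Weiler, Infinite staircases for Hirzebruch surfaces, arXiv:2010.08567.

\bibitem[BH1]{BH1} O.~Buse and R.~Hind, Symplectic embeddings of ellipsoids in dimension greater than four, \emph{Geom. Topol.} 15 (2011).

\bibitem[BH2]{BH2} O.~Buse and R.~Hind, Ellipsoid embeddings and symplectic packing stability, \emph{Compos. Math.} 149 (2013).

\bibitem[EH]{EH} I.~Ekeland and H.~Hofer, Symplectic topology and Hamiltonian dynamics II, \emph{Math. Z.} 203 (1990).

\bibitem[F]{For} F.~Forstneri\v c, \emph{Stein manifolds and holomorphic mappings}, 2nd ed., Springer, 2017.

\bibitem[Gr]{Gr} M.~Gromov, Pseudo holomorphic curves in symplectic manifolds, \emph{Invent. Math.} 82 (1985).

\bibitem[Gu]{Guth} L.~Guth, Symplectic embeddings of polydisks, \emph{Invent. Math.} 172 (2008).

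\bibitem[HK]{HK} R.~Hind and E.~Kerman, New obstructions to symplectic embeddings, \emph{Invent. Math.} 196 (2014).

\bibitem[K]{Kav} K.~Kaveh, Toric degenerations and symplectic geometry of smooth projective varieties, \emph{J. Lond. Math. Soc.} 99 (2019).

\bibitem[L]{Lu} G.~Lu, Gromov--Witten invariants and pseudo symplectic capacities, \emph{Israel J. Math.} 156 (2006).

\bibitem[MM]{MM} N.~Magill and D.~McDuff, Staircase symmetries in Hirzebruch surfaces, arXiv preprint, 2021.

\bibitem[MMW]{MMW} N.~Magill, D.~McDuff and M.~Weiler, Staircase patterns in Hirzebruch surfaces, \emph{Comment. Math. Helv.} 99 (2024), 437--508.

\bibitem[MPW]{MPW} N.~Magill, A.~R.~Pires and M.~Weiler, A classification of infinite staircases for Hirzebruch surfaces, arXiv:2308.08065.

\bibitem[Mc]{Mc} D.~McDuff, The Hofer conjecture on embedding symplectic ellipsoids, \emph{J. Differential Geom.} 88 (2011).

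\bibitem[MS]{ball} D.~McDuff and F.~Schlenk, The embedding capacity of $4$-dimensional symplectic ellipsoids, \emph{Ann. of Math.} 175 (2012).

\bibitem[MSi]{MSi} D.~McDuff and K.~Siegel, Sesquicuspidal curves, scattering diagrams, and symplectic nonsqueezing, arXiv preprint, 2024.

\bibitem[O]{OAI} OpenAI, preprint on symplectic ball packings in higher dimensions, 2026 (cited from memory).

\bibitem[R]{Rock} R.~T.~Rockafellar, \emph{Convex analysis}, Princeton University Press, 1970.

\bibitem[S]{Sch} F.~Schlenk, \emph{Embedding problems in symplectic geometry}, de Gruyter, 2005.

\bibitem[SY]{SY} K.~Siegel and Y.~Yao, On symplectic packing problems in higher dimensions, arXiv preprint, 2023.

\bibitem[T]{Tr} L.~Traynor, Symplectic packing constructions, \emph{J. Differential Geom.} 42 (1995).

\bibitem[U]{usher} M.~Usher, Infinite staircases in the symplectic embedding problem for four-dimensional ellipsoids into polydisks, arXiv:1801.06762.

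\bibitem[W]{WN} D.~Witt Nystr\"om, Okounkov bodies and the K\"ahler geometry of projective manifolds, arXiv preprint, 2015.

\end{thebibliography}

\end{document}
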